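\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,framed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setenumerate{label=(\roman*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\poly}{poly}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Null}{\mathcal N}
\newcommand{\Net}{\mathcal W}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}

\title{The null cone of tensors in finite precision:\\ NP-hardness and consequences for scaling algorithms}
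\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tensor can be scaled arbitrarily close to uniform quantum marginals exactly when it lies outside the null cone.
Deciding this is a geodesically convex problem, and the search for a polynomial-time method has driven much of non-commutative optimization.
We show that no such method can work in finite precision unless $\mathsf P=\NP$.
For absolute constants $c,C>0$, it is $\NP$-hard to distinguish $n\times n\times n$ tensors whose relative distance to the null cone is at most $2^{-2^{n^c}}$ from those for which it is at least $2^{-n^C}$.
Hence the guarantee that interior-point methods give for linear programming, a running time polynomial in the dimension and the logarithm of the condition number, has no finite-precision analogue for tensor scaling.
Under the exponential time hypothesis the time must be $2^{n^{\Omega(1)}}$, and unless $\NP=\mathsf{coNP}$ there are not even short certificates that survive rounding.
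Earlier obstructions concerned particular methods; these apply to every algorithm that tolerates rounding of its input.
\end{abstract}

\tableofcontents

%=============================================================================
\section{Introduction and summary of results}
%=============================================================================

The group $G=\mathrm{SL}(n,\C)^3$ acts on $\C^n\ot\C^n\ot\C^n$ by a change of basis in each factor.
The \emph{capacity} of a tensor $T$ is $\capa(T)=\inf_{g\in G}\norm{g\cdot T}$.
Tensors of capacity zero are called \emph{unstable} and form the \emph{null cone} $\Null$.
The others are \emph{semistable}, and they are exactly the tensors that can be scaled until all three quantum marginals are as close to uniform as we like~\cite{BGOWW}.
For torus actions the corresponding decision problem is a linear program, and for operator scaling it is also solvable in polynomial time~\cite{GGOW}.
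The case of tensors is the standard open problem of the area~\cite{GO,BFGOWW}.

Because $\log\norm{g\cdot T}$ is geodesically convex, most attacks have come from optimization.
First-order methods~\cite{BGOWW,BFGOWW,DSW} take time polynomial in the inverse accuracy, and trust-region methods~\cite{BFGOWW} take time polynomial in a diameter bound.
Franks and Reichenbach~\cite{FR} showed that both quantities can be exponential for tensors.
The same happens for linear programs, where interior-point methods remove the difficulty.
With this in mind, Hirai, Nieuwboer and Walter~\cite{HNW} developed interior-point methods on manifolds and asked whether better barriers would lead to better scaling algorithms.
Criscitiello, Nieuwboer and Walter~\cite{CNW} then proved that barriers for balls cannot give polynomial time.
Each of these obstructions concerns one family of algorithms, and leaves open that another method, or a more economical representation of the iterates, might succeed.

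Linear programming suggests what success would mean.
There, interior-point methods decide feasibility in time polynomial in the dimension and in the logarithm of the inverse distance to ill-posedness~\cite{Ren}, and they do so in finite precision~\cite{CP}.
The corresponding \emph{condition number} of a tensor is
\[
  \kappa(T)=\frac{\norm T}{\dist(T,\Null)}\in[1,\infty].
\]
One would like a numerical algorithm that recognizes semistable tensors in time $\poly(n,\log\kappa(T))$.
Such algorithms exist for torus actions and for operator scaling (Section~\ref{sec:compare}).

\begin{framed}
\noindent\textbf{Hardness result:}
It is $\NP$-hard to approximate the distance from a tensor to the null cone, even within a doubly exponential factor.
\end{framed}

\begin{framed}
\noindent\textbf{Algorithmic consequences:}
Unless $\mathsf P=\NP$, no finite-precision algorithm recognizes semistable tensors in time $\poly(n,\log\kappa)$, whatever barrier, cutting planes or data structures it uses.
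Under the exponential time hypothesis, the exponential running time of the known methods is unavoidable, up to a polynomial in the exponent.
\end{framed}

We do not prove that exact membership in $\Null$ is $\NP$-hard for rational tensors.
Our results leave room for an algorithm that relies on exact arithmetic.
They show that such an algorithm must in an essential way fail to tolerate rounding, even if we only ask it to be fast on well-conditioned inputs.

\subsection{The distance to the null cone}

The size $\abs\varphi$ of a 3-CNF formula is its number of variables plus its number of clauses.
We prove the following in Section~\ref{sec:main proof}.

\begin{thm}[Main reduction]\label{thm:main}
There are a constant $C$ and a polynomial-time algorithm which, given a 3-CNF formula $\varphi$ and an integer $k\geq10$ in unary, outputs a nonzero tensor $T\in\mathbb Q^{n\times n\times n}$ with $n\leq(\abs\varphi+k)^C$ and entries of bit length at most $n$, such that:
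\begin{enumerate}
\item If $\varphi$ is satisfiable, there is an unstable tensor $T'$ with $\abs{T'_{ijl}-T_{ijl}}\leq2^{-2^k}\abs{T_{ijl}}$ for all $i,j,l$.
\item If $\varphi$ is unsatisfiable, then $\dist(T,\Null)\geq2^{-n^C}\norm T$.
\end{enumerate}
\end{thm}

Taking $k=\abs\varphi+10$ gives:

\begin{cor}\label{cor:cond}
For some constants $c,C>0$ it is $\NP$-hard to distinguish rational $n\times n\times n$ tensors with $\kappa(T)\geq2^{2^{n^c}}$ from those with $\kappa(T)\leq2^{n^C}$.
\end{cor}

Many tensor problems are $\NP$-hard~\cite{HL}, including slice rank and orbit closure containment~\cite{BILPS}.
The null cone has been regarded as a likely exception, since it is governed by a convex problem.
The closest earlier work on approximate versions is that of B\"urgisser, Do\u{g}an, Makam, Walter and Wigderson~\cite{BDMWW} on distances between torus orbits.
They prove $\NP$-hardness for small approximation factors, and give algorithms for exponential factors that run in polynomial time under a version of the $abc$-conjecture.
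What matters in Corollary~\ref{cor:cond} is the size of the gap: it cannot be bridged by reading polynomially many bits of the input.

\subsection{Application: Finite-precision algorithms and certificates}

\begin{defn}[Sound algorithm]\label{def:sound}
A \emph{finite-precision algorithm} is given $n$ and has oracle access to a complex $n\times n\times n$ tensor $T$.
At a cost of $r$ steps it may request an entry to $r$ bits, and it then receives a Gaussian rational $z$ with $\abs{z-T_{ijl}}\leq2^{-r}\abs{T_{ijl}}$.
It is \emph{sound} if it never accepts an unstable tensor, whichever valid answers it receives.
\end{defn}

The oracle reports zero entries exactly and has relative error, so the model covers floating-point as well as fixed-point input.
Nothing is assumed about what the algorithm does with the answers.

\begin{thm}[No efficient numerical method]\label{thm:algorithms}
Suppose that a sound algorithm accepts every semistable rational tensor $T$ with entries of bit length at most $n$ within $t(n)\cdot\poly(\log\kappa(T))$ steps, when the oracle answers exactly.
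\begin{enumerate}
\item If $t$ is a polynomial, then $\mathsf P=\NP$.
\item If $t$ is a polynomial and the algorithm is allowed to be nondeterministic, then $\NP=\mathsf{coNP}$.
\item There is a constant $c>0$ such that $t(n)=2^{n^c}$ contradicts the exponential time hypothesis.
\end{enumerate}
\end{thm}

Part~(ii) concerns certificates.
The usual certificate of semistability is a scaling with nearly uniform marginals, which can need exponentially many bits~\cite{FR}.
For torus actions one avoids this by passing to logarithms or to a dual solution.
Part~(ii) says that for tensors no encoding gives short certificates that remain valid under rounding, unless $\NP=\mathsf{coNP}$.

\subsection{Main ideas}

By the Hilbert--Mumford criterion, instability is witnessed by a filtration, that is, by a flag together with real levels.
Convexity obstructs the obvious reduction from satisfiability.
If two assignments both give witnesses for the same tensor, then so does their midpoint, and the midpoint no longer encodes an assignment.
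We therefore let the \emph{perturbation} choose the assignment.
The task is to build an amplifier, in which a doubly exponentially small change of the tensor moves a flag by a visible amount, while every nearby tensor still forces that flag to be nontrivial.

The amplifier is based on the binary form
\begin{equation}\label{eq:cusp}
  (\xi_0+y\xi_1)^m(\xi_0-my\xi_1).
\end{equation}
It has a dominant root, which determines a flag.
It also has no term linear in $y$, so its coefficients are polynomials in $y^2$ and $y^3$.
The form thus recovers $y$ from $y^2$ and $y^3$, an operation familiar from the theory of seminormal rings~\cite{Swan}.
This turns a perturbation of size $\eps$ into one of size $\sqrt\eps$, and we compose $k$ such stages.

At $y=0$ the multiplicity of the root jumps from $m$ to $m+1$.
Each stage therefore loses a fraction of about $1/m$ of the level that it forces, and later stages magnify the loss.
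We take $m$ exponentially large and evaluate~\eqref{eq:cusp} by Newton's iteration for the square root.
As in multiple-precision arithmetic~\cite{Brent}, early iterations read their input less accurately than late ones.
This keeps the magnification per stage at $O(\log m)$.

It remains to put the construction inside a single tensor, in a way that withstands arbitrary perturbations.
We arrange that the block support is tight in the sense of Strassen~\cite{Str}.
A quantitative version of the Bia\l{}ynicki-Birula flow~\cite{BB} then turns any witness for a nearby tensor into one that respects the blocks.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects facts about filtrations.
Section~\ref{sec:networks} introduces networks of filtered maps and constructs the amplifier.
Section~\ref{sec:tensors} converts networks into tensors.
Section~\ref{sec:applications} deduces the results above, and Section~\ref{sec:outlook} lists open problems.

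%=============================================================================
\section{Preliminaries on filtrations}\label{sec:prelim}
%=============================================================================

All vector spaces are complex and finite-dimensional, with a Hermitian inner product.
Tensors carry the induced Euclidean norm.

\subsection{Levels and traces}

A \emph{filtration} of a space $E$ is a function $x\colon E\to\R\cup\{\infty\}$ for which there are a basis $e_1,e_2,\dots$ and reals $x_1,x_2,\dots$ with
\[
  x\Bigl(\sum_i c_ie_i\Bigr)=\min\{x_i:c_i\neq0\}.
\]
Such a basis is \emph{adapted} to $x$.
We call $x(v)$ the \emph{level} of $v$ and $\tr x=\sum_ix_i$ the \emph{trace}; it does not depend on the adapted basis.
If $E$ is a line, we write $x(E)$ for the level of its nonzero vectors.
Any two filtrations of $E$ have a common adapted basis, by the Bruhat decomposition.

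The dual basis with levels $-x_i$ defines a filtration of $E^*$, and adding levels defines a filtration of a tensor product.
We denote all induced filtrations by the same letter.
Expanding in adapted bases shows that the level of a contraction of two tensors is at least the sum of their levels.
It also shows that the following are equivalent for a linear map $L\colon E\to F$:
\begin{itemize}
\item $L$ has level at least $-a$ as an element of $E^*\ot F$;
\item $x(Lv)\geq x(v)-a$ for all $v\in E$;
\item $x(\phi\circ L)\geq x(\phi)-a$ for all $\phi$ in an adapted basis of $F^*$.
\end{itemize}

\begin{lem}\label{lem:link}
Let $L\in E\ot F$ have level at least $-a$ and be invertible as a map $E^*\to F$.
Set $\Delta=\tr x_E+\tr x_F+a\dim E$.
Then every nonzero $\phi\in E^*$ satisfies
\[
  0\leq x(L\phi)-x(\phi)+a\leq\Delta.
\]
\end{lem}
\begin{proof}
Take a basis of $E^*$ adapted to both $\phi\mapsto x(L\phi)+a$ and $\phi\mapsto x(\phi)$.
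On the basis vectors, the differences of the two filtrations are nonnegative and sum to $\Delta$.
So each lies in $[0,\Delta]$, and the bounds pass to minima.
\end{proof}

\subsection{The Hilbert--Mumford criterion}

\begin{lem}\label{lem:HM}
A tensor $T\in\C^n\ot\C^n\ot\C^n$ is unstable if and only if the three factors have filtrations such that $x(T)\geq0$ and the sum of the three traces is negative.
\end{lem}
\begin{proof}
The Hilbert--Mumford criterion~\cite[Thm.~2.1]{MFK} says that an unstable $T$ is driven to zero by a one-parameter subgroup of $G$.
Its weights give traceless filtrations with $x(T)>0$, and we lower one of them by a small constant.
Conversely, subtracting the mean level in each factor gives traceless filtrations with $x(T)>0$.
Multiplying each adapted basis vector $e_i$ by $e^{-sx_i}$ defines an element of $G$, and these elements drive $T$ to zero as $s\to\infty$.
\end{proof}

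\subsection{Splitting a filtration}

Let $h$ be a Hermitian operator on $E$.
A filtration is \emph{split} if it has an adapted basis of eigenvectors of $h$.
It is then the direct sum of its restrictions to the eigenspaces.
For split filtrations, the level of each block component of a tensor is at least the level of the whole tensor.
An element $g\in\mathrm{GL}(E)$ acts on filtrations by $(gx)(gv)=x(v)$, and this preserves traces.

\begin{lem}[Splitting]\label{lem:split}
There is a polynomial $P$ with the following property.
Consider at most three spaces of dimension at most $n$, each with a filtration $x$ and a Hermitian operator $h$ with integer eigenvalues in $[-H,H]$, where $H\geq1$.
Let $0<\eps\leq\frac12$.
Then each space has an invertible operator $g$ such that:
\begin{enumerate}
\item the filtrations $gx$ are split;
\item if $t$ is a tensor with at most three legs in these spaces, and $t$ is an eigenvector of the induced action of $h$, then there is a scalar $\gamma\neq0$ such that
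\[
  \norm{t'-t}\leq\eps^{P(n,H)}\quad\Longrightarrow\quad\norm{\gamma\,g\cdot t'-t}\leq\eps\,(3\norm t+1).
\]
\end{enumerate}
\end{lem}
\begin{proof}
In each space, order an adapted basis by decreasing level and let $F_j$ be the span of the first $j$ vectors.
This flag and the list of levels determine $x$.
Decompose a Pl\"ucker vector of $F_j$ into eigenvectors $\psi_{j,a}$ of $h$, with $a\in\Z$ and $\abs a\leq nH$.
Define $\nu=\eps/(2\sqrt n)$ and $\eps_1=\nu/(\sqrt2\,n(2nH)^{3/2})$.

Call $s\in\R$ \emph{bad} if, in some space and for some $j$, two of the nonzero numbers $e^{sa}\norm{\psi_{j,a}}$ have ratio in $[\eps_1,1/\eps_1]$.
Each pair of these numbers contributes an interval of length at most $2\log(1/\eps_1)$.
Hence some $s$ with
\[
  0\leq s\leq1+6n(2nH+1)^2\log(1/\eps_1)
\]
is not bad.
We fix it and work in one of the spaces.

Let $\Pi_j$ be the orthogonal projection onto $e^{sh}F_j$, and let $\psi$ be a unit Pl\"ucker vector of this subspace.
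One component of $\psi$, of weight $a$ say, exceeds all others by a factor $1/\eps_1$.
So $\norm{(h-a)\psi}\leq(2nH)^{3/2}\eps_1$.
The part of $h\psi$ orthogonal to $\psi$ has norm $\norm{(1-\Pi_j)h\Pi_j}_{\mathrm{HS}}=\norm{[h,\Pi_j]}_{\mathrm{HS}}/\sqrt2$.
Therefore $Q=\sum_j\Pi_j$ satisfies $\norm{[h,Q]}_{\mathrm{HS}}\leq\nu$.
Let $Q_0$ be the block-diagonal part of $Q$ for the eigenspaces of $h$.
Since the eigenvalues of $h$ are integers, $\norm{Q-Q_0}\leq\nu\leq\frac14$.

The eigenvalues of $Q$ are $1,2,3,\dots$, each simple, and its eigenvectors in order of decreasing eigenvalue span the flag $(e^{sh}F_j)$.
So $Q_0$ has simple spectrum, and it has unit eigenvectors within $2\nu$ of those of $Q$.
These are eigenvectors of $h$, because $Q_0$ commutes with $h$.
The unitary $U$ that takes the first eigenbasis to the second satisfies $\norm{U-1}\leq2\nu\sqrt n=\eps$.
Now $g=Ue^{sh}$ satisfies~(i).

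For~(ii), let $t$ have weight $w$ and put $\gamma=e^{-sw}$.
Then
\[
  \gamma\,g\cdot t'-t=(U\cdot t-t)+\gamma\,Ue^{sh}\cdot(t'-t)
\]
has norm at most $3\eps\norm t+e^{6sH}\norm{t'-t}$.
Finally, $e^{6sH}\leq\eps^{1-P(n,H)}$ for a suitable polynomial $P$.
\end{proof}

%=============================================================================
\section{Networks and the amplifier}\label{sec:networks}
%=============================================================================

We first prove hardness for a flexible system of constraints on filtrations.

\subsection{Networks}

\begin{defn}[Network]
A \emph{network} consists of finitely many coordinate spaces, called \emph{wires}, and finitely many tensors, called \emph{gates}.
Each leg of a gate lies in a wire or in the dual of a wire, with repetitions allowed.
One wire of dimension one is distinguished as the \emph{clock}.
A \emph{$\delta$-perturbation} of the network changes each gate by at most $\delta$ in norm.
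A choice $x$ of filtrations on the wires is \emph{$\eta$-feasible} if every gate has level at least $-\eta$.
\end{defn}

\begin{defn}[Live and dead networks]
A network is \emph{live} if it has a $0$-feasible $x$ with $x(\mathrm{clock})>0$.
It is \emph{$(\delta,K)$-dead} if $x(\mathrm{clock})\leq K\eta$ whenever $\eta\geq0$ and $x$ is $\eta$-feasible for some $\delta$-perturbation.
\end{defn}

We specify gates as multilinear maps $t\colon W_1\times\dots\times W_r\to W$.
If $x$ is $\eta$-feasible, then
\begin{equation}\label{eq:gate}
  x\bigl(t(v_1,\dots,v_r)\bigr)\geq x(v_1)+\dots+x(v_r)-\eta.
\end{equation}

\subsection{The network of a formula}

Fix a 3-CNF formula $\varphi$ and $k\geq10$, and set
\[
  J=k^2,\qquad m=2^J,\qquad\theta=2^{-20J}.
\]
The network has the following parts.

\paragraph{Multiples of the clock.}
We use lines $[R]$ indexed by positive integers, where $[1]$ is the clock.
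A line $[R]$ with $R=R'+R''$ is tied to $[R']$ and $[R'']$ by the two gates
\[
  1\in[R]\ot[R']^*\ot[R'']^*,\qquad1\in[R]^*\ot[R']\ot[R''].
\]
Any $R$ is reached with $O(\log R)$ such additions, and we include all lines needed below.
These gates stay nonzero under perturbation.
By induction, an $\eta$-feasible $x$ therefore satisfies
\begin{equation}\label{eq:multiples}
  \abs[\big]{x([R])-R\,x([1])}\leq(R-1)\eta.
\end{equation}

\paragraph{Nodes.}
For each variable of $\varphi$ there are wires $Y_{a,b,i}=\C^2$, for all $a,b\geq0$ with $a+b\leq k$ and all $0\leq i\leq(a+b)J$.
We call $\sigma=2^i$ the \emph{speed} of the node and $Y_{0,0,0}$ the \emph{output} of the variable.
We write $(\alpha,\beta)$ for coordinates on a node and $(\xi_0,\xi_1)$ for the dual coordinates.
Thus the vector $(\alpha,\beta)$ is the linear form $\alpha\xi_0+\beta\xi_1$ on the dual space.

\paragraph{Sources.}
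If $a+b=k$, the node $Y=Y_{a,b,i}$ has the \emph{source gate} $[\sigma]\to Y$, $1\mapsto(1,0)$.

\paragraph{Stages.}
If $a+b<k$, the node $Y=Y_{a,b,i}$ has private wires $V_0,\dots,V_J$.
Each is $\C^4$ with coordinates $(A,B,C,D)$.
There are three kinds of gates.
\begin{itemize}
\item The \emph{initial gate} is the map $Y^*\to V_0$, $(\xi_0,\xi_1)\mapsto(\xi_0,\xi_1,0,0)$.
\item For $1\leq j\leq J$, the \emph{Newton gate} is the trilinear map $V_{j-1}\times V_{j-1}\times Y_{a+1,b,i+j}\to V_j$ that is symmetric in its first two arguments and, when these agree, is given by
\begin{equation}\label{eq:newton}
\begin{aligned}
  A^+&=\alpha A^2+\theta\beta B^2, &\qquad C^+&=\alpha(2AC+B^2)+2\theta\beta BD,\\
  B^+&=2\alpha AB, & D^+&=2\alpha(BC+AD).
\end{aligned}
\end{equation}
\item The \emph{final gate} is the multilinear map
\[
  \Phi\colon Y^*\times V_J\times Y_{a+1,b,i+J}\times Y_{a+1,b,i+J}\times Y_{a,b+1,i+J}\to[(J+2)m\sigma]
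\]
given, with coordinates $(\alpha_l,\beta_l)$ on the last three arguments, by
\begin{equation}\label{eq:final}
\begin{aligned}
  \Phi={}&\alpha_1\alpha_2\alpha_3\,\xi_0A-\theta\beta_1\alpha_2\alpha_3\,(\xi_1B+2\xi_0C)\\
  &-2\theta^2\alpha_1\alpha_2\beta_3\,(\xi_1C+\xi_0D)-2\theta^2\beta_1\beta_2\alpha_3\,\xi_1D.
\end{aligned}
\end{equation}
\end{itemize}
To interpret~\eqref{eq:newton}, note that $A/B$ follows Newton's iteration for the square root of $\theta\beta/\alpha$, and that $C,D$ are the derivatives of $A,B$ with respect to this number.

\paragraph{Clauses.}
On the output of a variable, let $\ell_\pm(\alpha,\beta)=\beta\mp\frac\theta2\alpha$.
We associate $\ell_+$ with the variable and $\ell_-$ with its negation.
For each clause, the \emph{clause gate} is the product of the three forms associated with its literals, viewed as a trilinear map from three outputs to $[2]$.

\medskip
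The network has size $\poly(\abs\varphi,k)$.
Its wires have dimension at most four, and its gates have between two and six legs and bounded entries.

\subsection{Satisfiable formulas}

\begin{prop}\label{prop:sat}
If $\varphi$ is satisfiable, then the network becomes live after each source vector $(1,0)$ is replaced by a suitable $(1,y)$ with $\abs y\leq2^{-2^k}$.
\end{prop}
\begin{proof}
Fix a satisfying assignment.
For each variable put $\tau=\frac12$ if it is true and $\tau=-\frac12$ if it is false.
To the node $Y=Y_{a,b,i}$ we attach the nonzero number
\[
  y=\theta\,\tau^{2^a3^b}.
\]
For a source, $\abs y\leq2^{-2^k}$, and we use this $y$ in the source gate.

Give the line $[R]$ level $R$.
On a node of speed $\sigma$, give $(1,y)$ level $\sigma$ and $(0,1)$ level $0$.
This has two consequences that we use repeatedly.
\begin{itemize}
\item Linear forms on $Y^*$ have level at least $0$, and $\xi_0+y\xi_1$ has level $\sigma$.
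\item Linear forms on $Y$ have level at least $-\sigma$, and $\beta-y\alpha$ has level $0$.
\end{itemize}
The addition gates and the modified source gates have level $0$.
Each clause contains a true literal, whose form has level $0$.
The other two forms have level at least $-1$, so the clause gate has level at least $0$.

Now consider the stage of a node with number $y$ and speed $\sigma$.
Its input nodes $Y_{a+1,b,\cdot}$ have number $y^2/\theta$, and $Y_{a,b+1,\cdot}$ has number $y^3/\theta^2$.
On each $V_j$ define the linear forms
\[
  E=A+yB,\qquad F=B+2yC+2y^2D.
\]
Since $y\neq0$, the forms $B,D,E,F$ are a basis of $V_j^*$.
With $b_j=j2^j\sigma$, we filter $V_j$ by giving this basis the levels
\[
  x(B)=x(D)=-b_j,\qquad x(E)=-b_j+2^j\sigma,\qquad x(F)=-b_j+(2^j-1)\sigma.
\]
Every form on $V_j$ then has level at least $-b_j$.
To see that a gate into $V_j$ has level at least $0$, we check that pulling back does not lower the levels of these four forms.

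The initial gate pulls $B,D,E,F$ back to $\xi_1$, $0$, $\xi_0+y\xi_1$, $\xi_1$.
These have levels at least $0,0,\sigma,0$, as required.

For the $j$-th Newton gate, let $\pi=\theta\beta-y^2\alpha$.
This form has level $0$, while every form on the input node has level at least $-2^j\sigma$.
Expanding~\eqref{eq:newton} gives
\[
  E^+=\alpha E^2+\pi B^2,\qquad F^+=2\alpha EF+4y\pi BD.
\]
We have $b_j=2b_{j-1}+2^j\sigma$.
So the terms $\alpha E^2$, $\pi B^2$ and $\pi BD$ have level at least $-b_j+2^j\sigma$, and $\alpha EF$ has level at least $-b_j+(2^j-1)\sigma$.
Both $B^+$ and $D^+$ have level at least $-b_j$.

For the final gate, write each $\beta_l$ as a multiple of $\alpha_l$ plus a form of level $0$.
Every term of $\Phi$ that contains one of the latter forms has level at least $-b_J-2m\sigma$.
The remaining terms add up to $\alpha_1\alpha_2\alpha_3$ times
\[
  \xi_0A-y^2(\xi_1B+2\xi_0C)-2y^3(\xi_1C+\xi_0D)-2y^4\xi_1D\;=\;\xi_0E-y(\xi_0+y\xi_1)F.
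\]
The right-hand side has level at least $-b_J+m\sigma$, and $\alpha_1\alpha_2\alpha_3$ has level $-3m\sigma$.
Thus the form~\eqref{eq:final} has level at least $-b_J-2m\sigma=-(J+2)m\sigma$.
Its target line has level $(J+2)m\sigma$, so the gate has level at least $0$.

Hence $x$ is $0$-feasible, and the clock has level $1$.
\end{proof}

\subsection{Unsatisfiable formulas}

Call a vector or covector of a node \emph{central} if it has the form $(1,z)$ with $\abs z\leq1$.
We first show that a perturbed stage does not vanish on central arguments.

\begin{lem}\label{lem:nonzero}
Consider a stage of a $\theta^4$-perturbation of the network.
Choose a central $\xi\in Y^*$ and a central vector in each input node.
Let $v_0\in V_0$ be the image of $\xi$ under the initial gate, and let $v_j\in V_j$ be the value of the $j$-th Newton gate on $v_{j-1}$, $v_{j-1}$ and the chosen input.
Then the final gate is nonzero on $\xi$, $v_J$ and the chosen inputs.
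\end{lem}
\begin{proof}
Let $\rho_j=5^{j+1}$.
We claim that $v_j$ is a nonzero multiple of a vector $(1,B,C,D)$ with
\[
  \abs B\leq\rho_j,\qquad\abs C\leq\rho_j^2,\qquad\abs D\leq\rho_j^3.
\]
This is clear for $j=0$.
Suppose it holds for some $j<J$, and write $\rho=\rho_j$.
On the normalized vector, each coordinate of the perturbed Newton gate differs from the corresponding coordinate of
\[
  \bigl(1,\;2B,\;2C+B^2,\;2(BC+D)\bigr)
\]
by at most $2\theta\rho^4+4\sqrt2\,\theta^4\rho^6\leq8\theta\rho^6\leq\frac12$.
After we divide by the first coordinate, the other three are at most $4\rho+1$, $6\rho^2+1$ and $8\rho^3+1$ in absolute value.
This proves the claim for $j+1$.

On the normalized $v_J$, the first term of~\eqref{eq:final} equals $1$.
The other terms and the perturbation together contribute at most $17\theta\rho_J^3<1$.
\end{proof}

\begin{prop}\label{prop:unsat}
If $\varphi$ is unsatisfiable, then the network is $(\theta^4,m)$-dead.
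\end{prop}
\begin{proof}
Let $x$ be $\eta$-feasible for a $\theta^4$-perturbation, and write $c=x([1])$.
Suppose for a contradiction that $c>m\eta$.
For a node $Y$, let $\lambda(Y)$ be the largest level of a central vector.

We first observe that some central $\xi\in Y^*$ has $x(\xi)\geq-\lambda(Y)$.
If a central vector attains the highest level of $Y$, any $\xi$ will do.
Otherwise $Y$ has two distinct levels, $\lambda(Y)$ is the lower one, and the higher one is attained on a line spanned by some $(z,1)$ with $\abs z<1$.
The covector $(1,-z)$ annihilates this line, so it has level $-\lambda(Y)$.

Let $\eps_h=(2J+8)^h/m$.
We show by induction on $h=k-a-b$ that the node $Y=Y_{a,b,i}$ of speed $\sigma$ satisfies
\begin{equation}\label{eq:forced}
  \lambda(Y)\geq\sigma(1-\eps_h)c.
\end{equation}
For a source, the perturbed source vector is a multiple of a central vector.
By~\eqref{eq:gate} and~\eqref{eq:multiples}, its level is at least $\sigma(c-\eta)\geq\sigma(1-\eps_0)c$.

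For the inductive step, write $\eps=\eps_{h-1}$ and $\lambda=\lambda(Y)$.
Choose $\xi$ as above, and choose a central vector of largest level in each input node.
The vectors of Lemma~\ref{lem:nonzero} satisfy
\[
  x(v_0)\geq-\lambda-\eta,\qquad x(v_j)\geq2x(v_{j-1})+2^j\sigma(1-\eps)c-\eta.
\]
Therefore
\[
  x(v_J)\geq-m\lambda+Jm\sigma(1-\eps)c-(2m-1)\eta.
\]
The final gate takes a nonzero value in the line $[R]$, where $R=(J+2)m\sigma$.
So~\eqref{eq:gate} and~\eqref{eq:multiples} give
\[
  R(c+\eta)\geq x([R])\geq-\lambda+x(v_J)+3m\sigma(1-\eps)c-\eta.
\]
Rearranging and using $\sigma\geq1$,
\[
  (m+1)\lambda\geq m\sigma\Bigl(\bigl(1-(J+3)\eps\bigr)c-(J+4)\eta\Bigr).
\]
Since $\eta<c/m$ and $\eps\geq1/m$, it follows that
\[
  \lambda\geq\sigma c\Bigl(1-(J+3)\eps-\frac{J+5}m\Bigr)\geq\sigma c\bigl(1-(2J+8)\eps\bigr).
\]
This proves~\eqref{eq:forced}.

For $k\geq10$ we have $2J+8\leq2^{k-1}$, and hence $\eps_k\leq2^{-k}$.
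So the output of each variable contains a central vector of level at least $(1-2^{-k})c$.
On this vector $\ell_--\ell_+=\theta$, so at least one of the two forms has absolute value at least $\theta/2$.
Choose such a form and declare its literal false.

This defines an assignment, which violates some clause.
On the chosen vectors, the gate of that clause has absolute value at least $\theta^3/8$.
The perturbation changes the value by at most $2^{3/2}\theta^4$, so it stays nonzero.
Hence
\[
  3(1-2^{-k})c-\eta\leq x([2])\leq2c+\eta,
\]
which contradicts $c>m\eta$.
\end{proof}

\subsection{Normal form}

\begin{thm}\label{thm:network}
Given $\varphi$ and $k$, one can construct in polynomial time a network with at least $J$ wires whose gates have three legs, norm at most $1$, and rational entries of bit length $O(J)$, such that:
\begin{enumerate}
\item If $\varphi$ is satisfiable, the network can be made live by changing the entries of its gates by relative amounts of at most $2^{-2^k}$.
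\item If $\varphi$ is unsatisfiable, the network is $(2^{-O(J)},2)$-dead.
\end{enumerate}
\end{thm}
\begin{proof}
We modify the network above in five steps.
\begin{enumerate}[label=(\alph*)]
\item On each source node, use the coordinates $(\alpha,\alpha+\beta)$.
The change in Proposition~\ref{prop:sat} now replaces $(1,1)$ by $(1,1+y)$.
\item Add a line $O$ with the gates $1\in O^{\ot3}$ and $1\in(O^*)^{\ot3}$.
These force $\abs{x(O)}\leq\eta/3$.
Give every two-legged gate a third leg in $O$.
\item While a gate has more than three legs, merge two of them, lying in $U_1$ and $U_2$ say, into one leg in a new wire $U=U_1\ot U_2$.
Add the identity in $U^*\ot U_1\ot U_2$ as a gate.
This happens at most three times per gate.
\item Add lines $W_0,\dots,W_{J+1}$, let $W_{J+2}$ be the old clock, and add the gates $1\in W_j^*\ot W_j^*\ot W_{j+1}$.
The new clock is $W_0$.
\item Divide all gates by a fixed power of two, so that their norms are at most $1$.
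\end{enumerate}
For~(i), extend the filtrations from Proposition~\ref{prop:sat}.
Give $O$ level $0$, give each $U$ the product filtration, and give $W_j$ level $2^{j-J-2}$.

For~(ii), let $x$ be $\eta$-feasible for a $\delta$-perturbation of the new network, with $\delta$ a small constant multiple of $\theta^4$.
Contract the auxiliary gates from~(c) and undo~(a), (b) and~(e).
This gives a $\theta^4$-perturbation of the old network for which $x$ is $4\eta$-feasible.
By Proposition~\ref{prop:unsat}, $x(W_{J+2})\leq2^{J+2}\eta$.
The gates in~(d) give $x(W_{J+2})\geq2^{J+2}(x(W_0)-\eta)$.
Hence $x(W_0)\leq2\eta$.
\end{proof}

%=============================================================================
\section{From networks to tensors}\label{sec:tensors}
%=============================================================================

Throughout this section, $\Net$ is a network whose gates have three legs and norm at most $1$.

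\begin{thm}\label{thm:embed}
One can construct in polynomial time a tensor $T(\Net)\in\C^n\ot\C^n\ot\C^n$, each of whose entries is $0$, $1$, or a copy of an entry of a gate.
The number $n$ and the positions of the copies do not depend on the values of the gates.
Moreover, for an absolute constant $C$:
\begin{enumerate}
\item If a choice of values for the gates makes the network live, then the corresponding tensor is unstable.
\item If $\Net$ is $(\delta,2)$-dead with $0<\delta\leq\frac12$, then $\dist(T(\Net),\Null)\geq(\delta/n)^{n^C}$.
\end{enumerate}
\end{thm}

\subsection{The construction}

Let $M=\bigoplus_W(W\oplus W^*)$, summed over the wires, and let $d=\dim M$.
We view each gate as an element of $M^{\ot3}$.
Let $e\in M$ be the basis vector of the clock.
Let $\Omega\in M\ot M$ be the sum of the canonical elements of all $W\ot W^*$ and $W^*\ot W$; it is a symmetric permutation matrix.

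Take an index set $I$ of size $p=d/2+1$.
After adding unused wires, we may assume that $p\geq3$ and that $I$ contains two indices $s,s'$ for each gate and two further indices $u,u'$, all distinct.

We number the three tensor factors by $c\in\Z/3$.
Factor $c$ is the direct sum of a line $L^c$ and the blocks of $q=200d^2$ identical \emph{cells}.
Each cell contributes to factor $c$
\begin{itemize}
\item a copy $M^c_i$ of $M$ for each $i\in I$, and
\item a line $Z^c_{ij}$ for each ordered pair of distinct $i,j\in I$.
\end{itemize}
So $n=1+q(pd+p(p-1))$.
The tensor $T=T(\Net)$ is the sum over all cells of the following terms, with legs reordered to match the factors.
\begin{itemize}
\item \emph{Links:} $\Omega\ot1\in M^{c+1}_i\ot M^{c+2}_j\ot Z^c_{ij}$, for all $c$ and all $i\neq j$.
\item \emph{Gates:} for each gate $t$ with indices $s,s'$, the terms
\[
  t\in M^0_s\ot M^1_s\ot M^2_s,\qquad t\in M^0_{s'}\ot M^1_{s'}\ot M^2_{s'},\qquad1\in Z^0_{ss'}\ot Z^1_{ss'}\ot Z^2_{ss'}.
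\]
\item \emph{Clock:} $e^{\ot3}\in M^0_{u'}\ot M^1_{u'}\ot M^2_{u'}$, and $1\ot e\ot1\in L^c\ot M^{c+1}_u\ot Z^{c+2}_{uu'}$ for all $c$.
\end{itemize}
Different terms occupy different triples of blocks.
Two copies of $M$ in a cell are linked exactly when they lie in different factors and have different indices.
So each copy takes part in $2(p-1)=d$ links, and any two copies are linked to a common third.

\begin{proof}[Proof of Theorem~\ref{thm:embed}(i)]
Let $x$ be $0$-feasible with $x(e)>0$.
Together with the dual filtrations it defines a traceless filtration of $M$, in which $\Omega$ has level $0$.
Use it on every copy of $M$.
Give each $Z^c_{ij}$ level $0$ and each $L^c$ level $-x(e)$.
Then every term has level at least $0$, and the total trace is $-3x(e)<0$.
Apply Lemma~\ref{lem:HM}.
\end{proof}

\subsection{Tightness of the block support}

\begin{lem}\label{lem:tight}
The blocks can be labelled by integers of size $O(n^2)$ such that distinct blocks in the same factor have distinct labels, and the three labels of each term of $T$ sum to zero.
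\end{lem}
\begin{proof}
As free parameters take one triple $(l^c)_c$ with sum zero and, in each cell and for each $i\neq u'$, a triple $(h^c_i)_c$ with sum zero.
Put
\[
  h^{c+1}_{u'}=l^c+h^{c+1}_u-h^c_u.
\]
This triple also has sum zero.
Label $L^c$ by $l^c$, the copy $M^c_i$ by $h^c_i$, and $Z^c_{ij}$ by $-h^{c+1}_i-h^{c+2}_j$.
Substitution shows that the labels of each term sum to zero.

Next we check that distinct blocks in one factor have distinct labels as linear functions of the parameters.
Within one cell, the triples $(h^c_i)_c$ for $i\in I$ range independently over all triples with sum zero.
The label of $M^c_i$ involves only the index $i$.
That of $Z^c_{ij}$ involves exactly $i$ and $j$, and differs from that of $Z^c_{ji}$.

Moreover, every label in a cell depends on the parameters private to that cell.
This is clear except for $M^c_{u'}$, $Z^c_{uu'}$ and $Z^c_{u'u}$, whose labels are
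\[
  l^{c-1}+h^c_u-h^{c-1}_u,\qquad-l^{c+1}-h^{c+2}_u,\qquad-l^c+2h^c_u.
\]
So the labels in a cell differ from those in other cells and from $l^c$.

We must therefore avoid the zeros of fewer than $3n^2$ nonzero linear forms.
Their product does not vanish on the whole grid of parameters with values in $\{0,\dots,3n^2\}$.
\end{proof}

\subsection{Dead networks}

\begin{proof}[Proof of Theorem~\ref{thm:embed}(ii)]
We use two radii $\delta_2\leq\delta_1\leq\delta$, which are fixed at the end.
Suppose that an unstable tensor lies within $\delta_2$ of $T$, and take filtrations for it as in Lemma~\ref{lem:HM}.

\emph{Step 1: Separating the blocks.}
Let $h$ act on each block by its label.
By Lemma~\ref{lem:tight}, the eigenspaces of $h$ are the blocks, and $T$ has weight zero.
For small enough $\delta_2$, Lemma~\ref{lem:split} gives a tensor within $\delta_1$ of $T$ that has level at least $0$ for \emph{split} filtrations $x$ with negative total trace.
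We pass to block components.
From now on, every term of $T$ is replaced by a $\delta_1$-perturbation of it that has level at least $0$.

\emph{Step 2: Choosing a cell.}
For a link between the copies $M'$ and $M''$ with line $Z$, let
\[
  \Delta=\tr x_{M'}+\tr x_{M''}+d\,x(Z).
\]
The perturbed $\Omega$ is invertible, so $\Delta\geq0$ by Lemma~\ref{lem:link}.
Each copy lies in $d$ links and each line $Z$ in one.
Hence the total trace of a cell is the sum of $\Delta/d$ over its links, and is nonnegative.

Let $\Gamma=-\sum_cx(L^c)$.
Since the total trace is negative, $\Gamma$ exceeds the sum of the traces of the cells.
So $\Gamma>0$, and some cell has trace at most $\Gamma/q$.
We work in this cell from now on.
Each of its links satisfies
\[
  0\leq\Delta\leq\eta,\qquad\text{where }\eta=d\,\Gamma/q.
\]

\emph{Step 3: Identifying the copies.}
Let $\mu^c_i$ be the mean level of $M^c_i$, and let $y=x-\mu^c_i$ be the resulting traceless filtration of that copy.
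Write $S_i=\sum_c\mu^c_i$.
The bound on $\Delta$ gives $x(Z^c_{ij})\leq-\mu^{c+1}_i-\mu^{c+2}_j+\eta/d$.
Since $d\geq2$, summing over $c$ yields
\begin{equation}\label{eq:Z}
  \sum_cx(Z^c_{ij})\leq-S_i-S_j+2\eta.
\end{equation}

Consider a gate with indices $s,s'$.
Its third term makes the left-hand side of~\eqref{eq:Z} nonnegative for $(i,j)=(s,s')$.
So $S_s\leq\eta$ or $S_{s'}\leq\eta$.
Hence one of the two perturbed copies of the gate has $y$-level at least $-\eta$.
Likewise, every perturbed $\Omega$ has $y$-level at least $-\Delta/d\geq-\eta$.

The clock terms provide a perturbation $f$ of $e^{\ot3}$ with $y(f)+S_{u'}\geq0$, and perturbations $e_c$ of $e$ with
\[
  x(L^c)+y(e_c)+\mu^{c+1}_u+x(Z^{c+2}_{uu'})\geq0.
\]
Summing these inequalities and using~\eqref{eq:Z}, we get
\begin{equation}\label{eq:Gamma}
  \Gamma\leq y(f)+\sum_cy(e_c)+2\eta.
\end{equation}

By Lemma~\ref{lem:link}, a link, viewed as a map from the dual of one copy to the other copy, changes every $y$-level by at most $\eta$ in absolute value.
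Fix a reference copy and call it $M$.
Any copy $M'$ and $M$ are linked to a common $M''$.
The composition $M'\to(M'')^*\to M$ is within $O(\delta_1)$ of the identity, and changes $y$-levels by at most $2\eta$.
We move all legs to $M$ by these maps.

We now have one traceless filtration $y$ of $M$, and perturbations of size at most $\poly(n)\delta_1$ of the following tensors:
\begin{itemize}
\item each gate, with level at least $-7\eta$;
\item $\Omega$, with level at least $-5\eta$;
\item $e^{\ot3}$ and three copies of $e$, satisfying~\eqref{eq:Gamma} with $14\eta$ in place of $2\eta$.
\end{itemize}

\emph{Step 4: Separating the wires.}
Let $h'$ act on $M$ by $j$ on the $j$-th wire and by $-j$ on its dual.
The unperturbed tensors just listed are all eigenvectors of $h'$.
For small enough $\delta_1$, Lemma~\ref{lem:split} lets us assume that $y$ is split, while the perturbations remain of size at most $\delta/n$ times any prescribed constant.
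The levels of the listed tensors and the trace of $y$ are unchanged.
We again pass to block components.

The perturbations of $e$ and $e^{\ot3}$ have nonzero components along $e$ and $e^{\ot3}$.
So their levels are at most $y(e)$ and $3y(e)$, and
\begin{equation}\label{eq:Gamma2}
  \Gamma\leq6y(e)+14\eta.
\end{equation}

For each wire $W$, the component of the perturbed $\Omega$ in $W\ot W^*$ is invertible and has level at least $-5\eta$.
The corresponding numbers $\Delta$ from Lemma~\ref{lem:link} are nonnegative.
Since $y$ is traceless they sum to $5\eta d/2$, so each is at most $3d\eta$.
The inverse of this component is therefore a map close to the identity, from the summand $W^*$ of $M$ to the dual of the filtered space $W$, that lowers levels by at most $3d\eta$.
We apply these maps to the dual legs of the gates.
The result is a $\delta$-perturbation of $\Net$ for which the filtrations $y|_W$ are $(7+9d)\eta$-feasible.

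\emph{Step 5: Conclusion.}
Since $\Net$ is $(\delta,2)$-dead, $y(e)\leq2(7+9d)\eta$.
With~\eqref{eq:Gamma2} this gives
\[
  \Gamma\leq(98+108d)\eta\leq157d\,\eta=\frac{157d^2}q\,\Gamma<\Gamma,
\]
a contradiction.

It remains to fix the radii.
All labels and all norms of tensors above are at most $\poly(n)$.
So Step~4 is valid with $\delta_1=(\delta/n)^{\poly(n)}$, and Step~1 with $\delta_2=(\delta_1/n)^{\poly(n)}$.
Thus we may take $\delta_2=(\delta/n)^{n^C}$.
\end{proof}

%=============================================================================
\section{Applications}\label{sec:applications}
%=============================================================================

\subsection{The distance to the null cone}\label{sec:main proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Net$ be the network from Theorem~\ref{thm:network}, and let $T=T(\Net)$.
Then $n\leq\poly(\abs\varphi,k)$ and $\norm T\leq\poly(n)$.
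The entries of $T$ have bit length $O(J)$.
This is at most $n$, because $n\geq d^4\geq J^4$ and we may add unused wires.

If $\varphi$ is satisfiable, change the gates as in Theorem~\ref{thm:network}(i).
The resulting tensor $T'$ is unstable by Theorem~\ref{thm:embed}(i), and its entries differ from those of $T$ by relative amounts of at most $2^{-2^k}$.
If $\varphi$ is unsatisfiable, Theorem~\ref{thm:embed}(ii) applies with $\delta=2^{-O(J)}$.
It gives $\dist(T,\Null)\geq2^{-\poly(n)}\norm T$.
\end{proof}

\subsection{Finite-precision algorithms and certificates}

\begin{proof}[Proof of Theorem~\ref{thm:algorithms}]
Given $\varphi$, construct $T$ with $k=\abs\varphi+10$.
Simulate the algorithm with exact answers for $t(n)\cdot\poly(n^C)$ steps.
In cases~(i) and~(ii) this number is polynomial in $\abs\varphi$.
In case~(iii) we choose $c$ so that it is $2^{O(\abs\varphi^{1/4})}$.
In every case it is less than $2^k$ for large formulas.

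If $\varphi$ is unsatisfiable, then $\log_2\kappa(T)\leq n^C$, so the algorithm accepts within the allotted time.

If $\varphi$ is satisfiable, let $T'$ be the unstable tensor from Theorem~\ref{thm:main}(i).
Then $\abs{T_{ijl}-T'_{ijl}}\leq2^{1-2^k}\abs{T'_{ijl}}$.
The algorithm requests fewer than $2^k$ bits of any entry, so each answer it receives is also a valid answer for $T'$.
Being sound, it does not accept, on any computation path.

Thus the simulation accepts exactly the unsatisfiable formulas.
This proves~(i) and~(ii).
A formula in $v$ variables without repeated clauses has size $O(v^3)$.
So in case~(iii) we solve 3-SAT in time $2^{o(v)}$, contrary to the exponential time hypothesis~\cite{IP}.
\end{proof}

\subsection{Comparison with torus actions and operator scaling}\label{sec:compare}

We briefly explain why the guarantee excluded by Theorem~\ref{thm:algorithms} is a natural one.
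Nothing above depends on this subsection.
The definitions of $\Null$, $\capa$ and $\kappa$ make sense for any representation of a reductive group, in the setting of~\cite{BFGOWW}.

For a torus, discard all weight components of $v$ that are much smaller than $\dist(v,\Null)$.
The remaining vector is still semistable, so its weights contain $0$ in their convex hull.
A linear program verifies this, and the certificate only uses that certain large components are nonzero.

For general groups we have the following simple bound.

\begin{lem}
Every vector $v$ satisfies $\dist(v,\Null)\leq\capa(v)$.
\end{lem}
\begin{proof}
By the polar decomposition it suffices to consider group elements $e^X$ with $X$ Hermitian.
Let $v_+$ be the part of $v$ in the nonnegative eigenspaces of $X$.
Then $\norm{v_+}\leq\norm{e^X\cdot v}$, and $v-v_+$ is driven to zero by $e^{sX}$ as $s\to\infty$.
\end{proof}

Let $\gamma$ be the weight margin and $N$ the weight norm of the action.
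By the lemma and~\cite[Thm.~4.2]{BFGOWW}, gradient descent finds a scaling whose moment map has norm at most $\gamma/2$ within $O(N^2\gamma^{-2}\log(2\kappa))$ steps.
Such a scaling certifies semistability.
Each step changes the condition number of the scaling by a bounded factor, so the certificate tolerates rounding of $v$ to $\poly(N,1/\gamma,\log\kappa)$ bits.

For operator scaling, $1/\gamma$ is polynomial in $n$, which gives the desired guarantee.
For $n\times n\times n$ tensors one has $1/\gamma\leq n^{O(n)}$ (see~\cite{BFGOWW,FR}), which gives $t(n)=2^{O(n\log n)}$.
Theorem~\ref{thm:algorithms}(iii) matches this up to a polynomial in the exponent.

%=============================================================================
\section{Outlook}\label{sec:outlook}
%=============================================================================

Geodesic convexity does not suffice to make the null cone of tensors numerically tractable.
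The witnesses of instability for one tensor form a convex set, but those for all tensors in a tiny neighborhood can encode an $\NP$-complete problem.
Several questions remain.
\begin{itemize}
\item Is exact membership in the null cone decidable in polynomial time for rational tensors, or with polynomially many unit-cost arithmetic operations?
Neither possibility is excluded here.
\item Can the bound $2^{-n^C}$ in Theorem~\ref{thm:main}(ii) be raised to $1/\poly(n)$?
Both the parameter $\theta$ and Lemma~\ref{lem:split} lose exponential factors.
\item Do sound algorithms need time $2^{\Omega(n)}$?
Our reduction has a large polynomial overhead.
\item Which other actions are hard in this sense?
Natural candidates are cubic forms and the gauge action on tensor networks discussed in~\cite{HNW}.
Theorem~\ref{thm:network} reduces the question to an analogue of Theorem~\ref{thm:embed}.
\end{itemize}

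\end{document}
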